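\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\sa}{\mathrm{sa}}

\newtheorem{thrm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\title{All nuclear C*-algebras are Ulam stable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L05, 46B20, 39B82, 03E75}

\begin{document}

\begin{abstract}
We prove that every approximate *-homomorphism from a nuclear C*-algebra into
a von Neumann algebra is uniformly close to a *-homomorphism, with a universal
linear estimate. The maps need not be linear or measurable. The main new
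ingredient is a noncommutative Kalton--Roberts theorem: every C*-algebra is a
$K$-space. As an application, forcing axioms imply that a reduced product of
separable, unital, nuclear C*-algebras without nontrivial central projections
remembers all but finitely many of its factors.
\end{abstract}

\maketitle

Fix C*-algebras $A$ and $B$ and $\e>0$. A map $\Lambda$ from the unit ball
$A_{\leq 1}$ into $B$ is an \emph{$\e$-approximate *-homomorphism} if
$\|\Lambda(a)\|\leq 1+\e$ and each of
\begin{gather*}
\Lambda(a+b)-\Lambda(a)-\Lambda(b),\qquad \Lambda(za)-z\Lambda(a),\\
\Lambda(ab)-\Lambda(a)\Lambda(b),\qquad \Lambda(a^*)-\Lambda(a)^*
\end{gather*}
has norm at most $\e$, for all $a,b\in A_{\leq 1}$ and all scalars $|z|\leq 1$.
The first expression is considered only when $a+b\in A_{\leq 1}$. The Ulam
stability problem asks when such a map must be uniformly close to a
*-homomorphism (see \cite{MV:Ulam}, \cite[\S5]{FGVV}, \cite{AFT}). We solve it
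for nuclear domains and von Neumann algebra targets.

\begin{thrm}\label{T.1}
There is a universal constant $K$ with the following property. If $A$ is a
nuclear C*-algebra, $M$ is a von Neumann algebra and
$\Lambda\colon A_{\leq 1}\to M$ is an $\e$-approximate *-homomorphism, then
some *-homomorphism $\Theta\colon A\to M$ satisfies
$\|\Theta(a)-\Lambda(a)\|\leq K\e$ for all $a\in A_{\leq 1}$.
\end{thrm}

The problem comes from Farah's proof that Todorcevic's Axiom, TA, makes all
automorphisms of the Calkin algebra inner (\cite{Fa}). There the axiom reduces
an automorphism to sequences of approximate *-homomorphisms on
finite-dimensional blocks. These maps are not linear, and they are corrected by
averaging over the compact unitary group of each block
(\cite[Theorem~5.1]{Fa}). McKenney and Vignati extended the correction to
arbitrary targets, and to AF domains when the target is a von Neumann algebra
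(\cite{MV:Ulam}). Maps between abelian algebras had been studied by \v Semrl
(\cite{Se}). The closest earlier work is that of Alekseev, Farah and Thom
(\cite{AFT}), who proved stability with von Neumann algebra targets for several
classes of nuclear algebras. Theorem~\ref{T.1} needs no structural assumption
beyond nuclearity, and the algebra may be nonseparable or non-unital.

For \emph{linear} maps the conclusion of Theorem~\ref{T.1} is due to Johnson
(\cite{Jo:AMNM}). The difficulty with nonlinear maps is that errors accumulate
when additivity is applied to long sums. We show that on a C*-algebra they do
not. A map $F\colon X\to Y$ between Banach spaces is
\emph{$\delta$-quasilinear} if it is homogeneous and
\[
\|F(a+b)-F(a)-F(b)\|\leq \delta(\|a\|+\|b\|)\qquad\text{for all } a,b\in X.
\]

\begin{thrm}\label{T.2}
There is a universal constant $K_0$ such that the following hold for every
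C*-algebra $A$, every Banach space $Y$ and every $\delta$-quasilinear map
$F\colon A\to Y$.
\begin{enumerate}
\item[(a)] $\|F(\sum_i a_i)-\sum_i F(a_i)\|\leq K_0\delta\sum_i\|a_i\|$ for
every finite family $(a_i)$.
\item[(b)] If $Y=\bbC$, then some linear functional $\ell$ satisfies
$|F(a)-\ell(a)|\leq K_0\delta\|a\|$ for all $a\in A$.
\end{enumerate}
\end{thrm}

Clause (b) says that every C*-algebra is a \emph{$K$-space}. Equivalently,
every quasi-Banach extension of it by a one-dimensional space splits
(\cite{Ka}). For abelian algebras this is the 1983 theorem of Kalton and
Roberts (\cite{KR}). To our knowledge the noncommutative case was open even for
$\cK(H)$ and $\cB(H)$; see \cite{CC} for background.

An $\e$-approximate *-homomorphism $\Lambda\colon A_{\leq 1}\to B$ is an
\emph{$\e$-approximate *-isomorphism} if $\|\Lambda(a)\|\geq\|a\|-\e$ for all
$a\in A_{\leq 1}$ and every element of $B_{\leq 1}$ is within $\e$ of the range
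of $\Lambda$.

\begin{thrm}\label{T.3}
There is a universal $\e_0>0$ such that if $A$ is separable and nuclear and
there is an $\e_0$-approximate *-isomorphism from $A_{\leq 1}$ into a
C*-algebra $B$, then $A\cong B$.
\end{thrm}

This supplies the correction step of Farah's method when the blocks are
arbitrary separable nuclear algebras. We write MA for Martin's Axiom for
$\aleph_1$ dense sets.

\begin{thrm}\label{T.4}
Assume TA and MA. Let $A_n$ and $B_n$, for $n\in\bbN$, be nonzero, separable,
unital, nuclear C*-algebras without nontrivial central projections. Then
$\prod_nA_n/\bigoplus_nA_n\cong\prod_nB_n/\bigoplus_nB_n$ if and only if there
is a bijection $g$ between cofinite subsets of $\bbN$ such that
$A_n\cong B_{g(n)}$ for all $n$ in its domain.
\end{thrm}

Special cases, beginning with UHF algebras, were proved in \cite{McK} and
\cite{MV:Forcing}; see also \cite{AFT}. Under the Continuum Hypothesis the
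conclusion fails already for matrix algebras (\cite{Gh}).
Theorems~\ref{T.1}--\ref{T.3} use no additional set-theoretic axioms.

\subsection{Terminology and Notation}
The self-adjoint part of $A$ is $A_{\sa}$, and $\cU(A)$ is its unitary group.
We consider $A$ as a subalgebra of the von Neumann algebra $A^{**}$, whose
predual is $A^*$. For maps defined on $A_{\leq 1}$ we let
$\|F-G\|=\sup_{a\in A_{\leq 1}}\|F(a)-G(a)\|$.

We write $O(\delta)$ for a quantity bounded by a universal multiple of
$\delta$, and $x\approx y$ for $\|x-y\|=O(\delta)$. A number $\delta>0$ is
\emph{small} if it is below a suitable universal constant. None of these
constants depends on the algebras, maps or elements involved.

\subsubsection*{A rough outline of the proof of Theorem~\ref{T.1}}
A bounded family in a C*-algebra whose sum is zero is the divergence of a
bounded flow on an expander graph (Lemma~\ref{L.flow}). This replaces one long
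sum by many short ones and proves Theorem~\ref{T.2}. By Theorem~\ref{T.2}(b), an
approximate *-homomorphism is approximately weakly continuous, and therefore it
extends to $A^{**}$ (Proposition~\ref{P.bidual}). On finite-dimensional
subalgebras of $A^{**}$ we correct the extension by Farah's averaging argument
(Proposition~\ref{P.fd}). If $A$ is nuclear, its identity map is a limit of
convex combinations of maps built from such subalgebras. By
Theorem~\ref{T.2}(a) the same convex combinations can be applied to the
corrected maps, and the result is a linear approximation to $\Lambda$
(Proposition~\ref{P.linear}). Johnson's argument then applies.

\section{All C*-algebras are $K$-spaces}\label{S.K}

In this section we prove Theorem~\ref{T.2}. Expanders, in the form of
concentrators, already appear in \cite{KR}. We use them through a Poincar\'e
inequality with values in $A^*$. The idea of transferring a spectral gap along
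a uniformly continuous map into Hilbert space is Ozawa's (\cite{Oz}; see also
\cite{Ch}), and such maps on preduals were studied in \cite{Ra}. Thus
Lemma~\ref{L.Poincare} is essentially known, but we include a direct proof.

Two published facts will be needed. The first concerns the
Margulis--Gabber--Galil graphs (\cite[Theorem~8.2]{HLW}). For every $m\geq 1$
there are permutations $\sigma_1,\dots,\sigma_8$ of $V=(\bbZ/m\bbZ)^2$ defining
an $8$-regular graph whose second eigenvalue is at most $5\sqrt2$. Hence every
map $\xi$ from $V$ into a Hilbert space satisfies
\begin{equation}\label{E.gap}
\bbE_{v,w}\|\xi(v)-\xi(w)\|^2\leq 9\,\bbE_{v,j}\|\xi(v)-\xi(\sigma_jv)\|^2,
\end{equation}
where $\bbE$ denotes the average over $v,w\in V$ and $1\leq j\leq 8$.

The second is the Powers--St\o rmer inequality in the standard form of $A^{**}$
(\cite[Lemma~2.10]{Ha:Standard}). There is a map $f\mapsto\xi_f$ from the
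positive functionals on $A$ into a Hilbert space such that $\|\xi_f\|^2=\|f\|$
and
\begin{equation}\label{E.PS}
\|\xi_f-\xi_g\|^2\leq\|f-g\|\leq\|\xi_f-\xi_g\|\,\|\xi_f+\xi_g\|.
\end{equation}

We write $f=f_+-f_-$ for the Jordan decomposition of a self-adjoint functional.
A sharper form of the next lemma is due to Kosaki (\cite{Ko}).

\begin{lemma}\label{L.Jordan}
Let $f,g\in A^*$ be self-adjoint, and let $t=\|f-g\|$ and $s=\|f\|+\|g\|$. Then
$\|f_\pm-g_\pm\|\leq 6\sqrt{ts}$.
\end{lemma}

\begin{proof}
Let $p$ and $q$ be the support projections of $f_+$ and $g_+$ in $A^{**}$. Then
$f_+(x)=f(pxp)$ for all $x$, and
\[
g_+(1)=g(q)\leq f(q)+t\leq f(p)+t\leq g(p)+2t.
\]
Therefore $g_+(1-p)+g_-(p)\leq 2t$. For $\|x\|\leq 1$ we have
\[
f_+(x)-g_+(x)=(f-g)(pxp)-g_-(pxp)-g_+((1-p)x)-g_+(px(1-p)).
\]
The first two terms have absolute values at most $t$ and $2t$. By the
Cauchy--Schwarz inequality, each of the last two has absolute value at most
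$\sqrt{2ts}$. Since $t\leq s$, the total is at most $6\sqrt{ts}$. For the
negative parts, consider $-f$ and $-g$.
\end{proof}

Let $C=36^4$.

\begin{lemma}\label{L.Poincare}
If $f\colon V\to A^*$ takes self-adjoint values and $\sum_vf(v)=0$, then
\[
\bbE_v\|f(v)\|\leq C\,\bbE_{v,j}\|f(v)-f(\sigma_jv)\|.
\]
\end{lemma}

\begin{proof}
Let $D=\bbE_v\|f(v)\|$ and $\Delta=\bbE_{v,j}\|f(v)-f(\sigma_jv)\|$, and write
$\xi_\pm(v)=\xi_{f(v)_\pm}$. By \eqref{E.gap}, \eqref{E.PS},
Lemma~\ref{L.Jordan} and the Cauchy--Schwarz inequality,
\begin{align*}
\bbE_{v,w}\|\xi_\pm(v)-\xi_\pm(w)\|^2
&\leq 9\,\bbE_{v,j}\|f(v)_\pm-f(\sigma_jv)_\pm\|\\
&\leq 54\sqrt{2\Delta D}\leq 81\sqrt{\Delta D}.
\end{align*}
Also $\bbE_{v,w}\|\xi_\pm(v)+\xi_\pm(w)\|^2\leq 4D$. Since $f$ has mean zero,
the second inequality in \eqref{E.PS} gives
\begin{align*}
D\leq\bbE_{v,w}\|f(v)-f(w)\|
&\leq\sum_\pm\bbE_{v,w}\|\xi_\pm(v)-\xi_\pm(w)\|\,\|\xi_\pm(v)+\xi_\pm(w)\|\\
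&\leq 2\cdot 9(\Delta D)^{1/4}\cdot 2D^{1/2}=36\,\Delta^{1/4}D^{3/4}.
\end{align*}
Hence $D\leq 36^4\Delta$.
\end{proof}

\begin{lemma}\label{L.flow}
Assume $x(v)\in A$, for $v\in V$, satisfy $\|x(v)\|\leq t$ and $\sum_vx(v)=0$.
Then there are $y(v,j)\in A$ of norm at most $Ct$ such that
\[
x(v)=\sum_{j=1}^8\bigl(y(v,j)-y(\sigma_j^{-1}v,j)\bigr)
\qquad\text{for all }v\in V.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the real Banach space of functions $V\to A_{\sa}$ with sum zero,
under the supremum norm. The displayed formula defines an operator
\[
T\colon\ell_\infty(V\times\{1,\dots,8\};A_{\sa})\to Z.
\]
The dual of $A_{\sa}$ is the space of self-adjoint functionals, and constant
functions from $V$ into this dual annihilate $Z$. Therefore every
$\varphi\in Z^*$ has the form $\varphi(x)=\sum_vf(v)(x(v))$ with $f$ as in
Lemma~\ref{L.Poincare}. Since $(T^*\varphi)(v,j)=f(v)-f(\sigma_jv)$, that lemma
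gives
\[
\|\varphi\|\leq\sum_v\|f(v)\|
\leq\frac C8\sum_{v,j}\|f(v)-f(\sigma_jv)\|=\frac C8\|T^*\varphi\|.
\]
An operator between Banach spaces whose adjoint is bounded below by $c$ maps
the open unit ball onto a set containing the open ball of radius $c$. Hence
every $x\in Z$ is equal to $Ty$ for some $y$ with $\|y\|\leq\frac C4\|x\|$.
Apply this to the real and imaginary parts of the given family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.2}]
(a) Suppose first that $x(v)$ and $y(v,j)$ are as in Lemma~\ref{L.flow}. Each
$x(v)$ is a sum of $16$ terms of norm at most $Ct$. Applying quasilinearity $15$
times, we get
\[
\Bigl\|F(x(v))-\sum_{j=1}^8\bigl(F(y(v,j))-F(y(\sigma_j^{-1}v,j))\bigr)\Bigr\|
\leq 256\,C\delta t.
\]
When we sum over $v$ the terms involving $y$ cancel, because each $\sigma_j$ is
a permutation. Therefore
\begin{equation}\label{E.cancel}
\Bigl\|\sum_vF(x(v))\Bigr\|\leq 256\,C\delta t\,|V|.
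\end{equation}

Now let $x_1,\dots,x_n$ be nonzero elements of $A$ with sum zero, and fix $t>0$.
Replace $x_i$ by $k_i=\lceil\|x_i\|/t\rceil$ copies of $x_i/k_i$. Then append
zeros until the number of terms is a perfect square, not greater than
$4\sum_ik_i$. By homogeneity this does not change the sum of the values of $F$.
Thus \eqref{E.cancel} gives
\[
\Bigl\|\sum_iF(x_i)\Bigr\|\leq 1024\,C\delta\Bigl(\sum_i\|x_i\|+nt\Bigr).
\]
Let $t\to0$. Applying the result to the nonzero members of the family
consisting of the $a_i$ and $-\sum_ia_i$, we obtain (a) with $K_0=2048\,C$.

(b) This is the standard Hahn--Banach argument. Let $G=\operatorname{Re}F$ and
$c=K_0\delta$, and let $p(a)$ be the infimum of $\sum_i(G(a_i)+c\|a_i\|)$ over
all finite decompositions $a=\sum_ia_i$. By (a) we have
$G(a)\leq p(a)\leq G(a)+c\|a\|$, and $p$ is sublinear. Fix a real-linear
functional $\ell_0\leq p$. Considering $a$ and $-a$, we see that
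$|\ell_0(a)-G(a)|\leq c\|a\|$. Let $\ell(a)=\ell_0(a)-i\ell_0(ia)$. Then $\ell$
is complex-linear, and $\ell-F$ is homogeneous with real part $\ell_0-G$.
Multiplying $a$ by a suitable scalar of modulus one gives
$|\ell(a)-F(a)|\leq c\|a\|$.
\end{proof}

\section{The toolbox}

\subsection{Homogeneous maps}
A \emph{$\delta$-morphism} between C*-algebras is a $\delta$-quasilinear map $F$
such that for all $a$ and $b$
\begin{gather*}
\|F(a)\|\leq(1+\delta)\|a\|,\qquad \|F(a^*)-F(a)^*\|\leq\delta\|a\|,\\
\|F(ab)-F(a)F(b)\|\leq\delta\|a\|\|b\|.
\end{gather*}

\begin{lemma}\label{L.basic}
Assume $\delta$ is small.
\begin{enumerate}
\item A homogeneous map within $O(\delta)$ of a $\delta$-approximate
*-homomorphism, or of a $\delta$-morphism, is an $O(\delta)$-morphism.
\item Every $\delta$-approximate *-homomorphism is within $\delta$ of an
$O(\delta)$-morphism.
\item If $F$ is a $\delta$-morphism, then $\|F(a)-F(b)\|\leq2\|a-b\|+3\delta$
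for all $a,b$ in the unit ball.
\item If $A$ is unital and $F\colon A\to B$ is a $\delta$-morphism, then there
are a projection $q\in B$ and an $O(\delta)$-morphism $G\colon A\to qBq$ such
that $G(1)=q$ and $\|G-F\|=O(\delta)$. If $F$ is linear then so is $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By homogeneity it suffices to check quasilinearity when $\|a\|+\|b\|=1$, and
the other conditions when $\|a\|=\|b\|=1$. In each case the triangle inequality
applies.

(2) Choose a unit vector $a$ in every one-dimensional subspace of $A$, and let
$F(za)=z\Lambda(a)$ for $z\in\bbC$. Then $\|F-\Lambda\|\leq\delta$, and (1)
applies.

(3) Apply quasilinearity to $a=(a-b)+b$.

(4) Since $F(1)\approx F(1)^*\approx F(1)^2$, functional calculus gives a
projection $q\approx F(1)$. For $\|a\|\leq1$ we have
$F(a)\approx F(1)F(a)F(1)\approx qF(a)q$. Fix a state $\omega$ on $A$, let
$G(a)=qF(a)q+\omega(a)(q-qF(1)q)$, and use (1).
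\end{proof}

\subsection{Approximate representations}
The following is the theorem of Grove--Karcher--Ruh and Kazhdan (\cite{GKR},
\cite{Kaz}; see also \cite{BOT}). We recall a proof, since we need the
representation to be norm-continuous and to take values in a given algebra. The
\emph{defect} of a map $f$ on a group is $\sup_{g,h}\|f(gh)-f(g)f(h)\|$.

\begin{lemma}\label{L.Kazhdan}
Let $G$ be a compact metrizable group and $M\subseteq\cB(H)$ a von Neumann
algebra. Assume $f\colon G\to\cU(M)$ is norm-Borel, has norm-separable range,
and has defect $\eta\leq1/8$. Then some norm-continuous homomorphism
$\pi\colon G\to\cU(M)$ satisfies $\|\pi(g)-f(g)\|\leq4\eta$ for all $g$.
\end{lemma}

\begin{proof}
Let $f_1(g)=\int f(gh)f(h)^*\,dh$, a Bochner integral with respect to Haar
measure. Then $f_1\colon G\to M$ is norm-continuous and within $\eta$ of $f$.
Define an isometry $W\colon H\to L^2(G,H)$ by $(W\xi)(h)=f(h)^*\xi$, and let
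$\lambda$ be the left regular representation. We have $f_1(g)=W^*\lambda_gW$ and
$\|\lambda_gW-Wf(g)\|\leq\eta$. Hence $\|(1-WW^*)\lambda_gW\|\leq\eta$ for all
$g$, and
\[
\|f_1(gh)-f_1(g)f_1(h)\|=\|W^*\lambda_g(1-WW^*)\lambda_hW\|\leq\eta^2.
\]
Since $f_1(1)=1$ and $f_1(g^{-1})=f_1(g)^*$, the contraction $f_1(g)$ is
invertible and within $\eta^2$ of its unitary part $f_2(g)$. The map $f_2$ is
norm-continuous, it is within $2\eta$ of $f$, and its defect is at most
$4\eta^2\leq\eta/2$. Iterating, we obtain a uniformly convergent sequence whose
limit is as required.
\end{proof}

\subsection{Nuclear C*-algebras}
We shall use three published theorems. The first combines
\cite[Theorem~1.4]{HKW} with the structure theorem for order zero maps
(\cite{WZ}).

\begin{thm}[Hirshberg--Kirchberg--White]\label{T.HKW}
Let $A$ be nuclear. There are a net of finite-dimensional C*-algebras $D_i$ and
completely positive contractions $\psi_i\colon A\to D_i$ and
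$\varphi_i\colon D_i\to A$ such that $\|\varphi_i\psi_i(a)-a\|\to0$ for all
$a\in A$, and each $\varphi_i$ is a finite convex combination of contractive
order zero maps $D_i\to A$. Each of these order zero maps has the form
$x\mapsto h\rho(x)$, where $h\in A$ is a positive contraction and
$\rho\colon D_i\to A^{**}$ is a *-homomorphism. \qed
\end{thm}

\begin{thm}[Haagerup, \cite{Ha:Amenable}]\label{T.Haagerup}
A unital nuclear C*-algebra $A$ has an approximate diagonal of norm one. That
is, there is a net of finite sums $\sum_ka_k\otimes b_k$ with
$\sum_k\|a_k\|\|b_k\|\leq1$ such that $\sum_ka_kb_k\to1$ and, for every
$x\in A$,
\[
\sum_k(xa_k\otimes b_k-a_k\otimes b_kx)\to0
\]
in the projective tensor norm. \qed
\end{thm}

\begin{thm}[Christensen--Sinclair--Smith--White--Winter, \cite{CSSWW}]
\label{T.KK}
There is a universal $\gamma>0$ with the following property. If $A$ and $B$ are
C*-subalgebras of $\cB(H)$, $A$ is separable and nuclear, and the Hausdorff
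distance between $A_{\leq1}$ and $B_{\leq1}$ is less than $\gamma$, then
$A\cong B$. \qed
\end{thm}

\section{Finite-dimensional domains}

The next proposition is \cite[Theorem~5.1]{Fa} for an arbitrary von Neumann
algebra target; compare \cite{MV:Ulam}. We follow Farah's plan, which is to
correct the map on the unitary group and then recover a *-homomorphism from the
one-parameter subgroups.

\begin{prop}\label{P.fd}
Assume $D$ is a finite-dimensional C*-algebra, $M$ is a von Neumann algebra,
$\delta$ is small and $F\colon D\to M$ is a $\delta$-morphism. Then $F$ is
within $O(\delta)$ of a *-homomorphism $\theta\colon D\to M$.
\end{prop}

\begin{proof}
By Lemma~\ref{L.basic}(4) we may pass to a corner of $M$ and assume $F(1)=1$.
(If the corner is zero, take $\theta=0$.) For $u\in\cU(D)$ we have
$F(u)^*F(u)\approx1\approx F(u)F(u)^*$, so $F(u)$ is within $O(\delta)$ of a
unitary. Partition $\cU(D)$ into finitely many Borel sets of diameter at most
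$\delta$. By Lemma~\ref{L.basic}(3) there is $f\colon\cU(D)\to\cU(M)$, constant
on each piece, such that $f(u)\approx F(u)$ for all $u$. The defect of $f$ is
$O(\delta)$. Hence Lemma~\ref{L.Kazhdan} gives a norm-continuous homomorphism
$\pi\colon\cU(D)\to\cU(M)$ such that $\pi(u)\approx F(u)$ for all $u$.

For $h\in D_{\sa}$ let $\theta(h)\in M_{\sa}$ be the generator defined by
$\pi(e^{ith})=e^{it\theta(h)}$. The Lie--Trotter formula shows that $\theta$ is
real-linear, and we extend it to a complex-linear map on $D$. Differentiating
the identity
$\theta(e^{ith}ke^{-ith})=e^{it\theta(h)}\theta(k)e^{-it\theta(h)}$ shows that
$\theta$ preserves commutators.

Let $p\in D$ be a projection. Since $e^{2\pi ip}=1$, the spectrum of $\theta(p)$
is a finite set of integers. Its spectral projection at $n$ is
\[
q_n=\frac1{2\pi}\int_0^{2\pi}e^{-int}e^{it\theta(p)}\,dt.
\]
Uniformly in $t$ we have $e^{it\theta(p)}\approx e^{it}F(p)+F(1-p)$. Hence for
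$n\notin\{0,1\}$ we get $\|q_n\|=O(\delta)<1$, and so $q_n=0$. Thus $\theta(p)$
is a projection. When $p=1$ the same argument gives $q_0=0$, so $\theta(1)=1$.

If $p$ and $p'$ are orthogonal projections, then $\theta(p)+\theta(p')$ is a
projection, and therefore $\theta(p)\theta(p')=0$. The spectral theorem now
gives $\theta(h^2)=\theta(h)^2$ for all $h\in D_{\sa}$. Thus $\theta$ preserves
anticommutators as well as commutators, and it is a unital *-homomorphism.

Every $u\in\cU(D)$ is of the form $e^{ih}$, so $\theta(u)=\pi(u)\approx F(u)$.
Every element of $D_{\leq1}$ is the mean of two unitaries, and therefore
$\|\theta-F\|=O(\delta)$.
\end{proof}

\section{Extension to the bidual}

A nuclear C*-algebra need not have any nonzero finite-dimensional subalgebras,
but its bidual has many. The following proposition makes them available. It
does not require nuclearity.

\begin{prop}\label{P.bidual}
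Assume $A$ is a C*-algebra, $M$ is a von Neumann algebra and $\delta$ is small.
Every $\delta$-morphism $F\colon A\to M$ extends to an $O(\delta)$-morphism
$\tilde F\colon A^{**}\to M$.
\end{prop}

\begin{proof}
All limits in this proof are weak* limits. Choose a unit vector $x$ in every
one-dimensional subspace of $A^{**}$. By Goldstine's theorem and compactness,
there is a net $(a_i)$ in $A_{\leq1}$ such that $a_i\to x$ and $F(a_i)$
converges. If $x\in A$, take the constant net. Let $\tilde F(x)=\lim_iF(a_i)$,
and extend $\tilde F$ by homogeneity. Then $\tilde F$ extends $F$, and for
every $x\in A^{**}$ there is a net $(a_i)$ in $A$ such that
\begin{equation}\label{E.net}
\|a_i\|\leq\|x\|,\qquad a_i\to x,\qquad F(a_i)\to\tilde F(x).
\end{equation}
In particular $\|\tilde F(x)\|\leq(1+\delta)\|x\|$.

For $\omega$ in the unit ball of $M_*$, the map $\omega\circ F$ is
$\delta$-quasilinear. By Theorem~\ref{T.2}(b) there is a linear functional
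$\ell_\omega$ such that $|\omega(F(a))-\ell_\omega(a)|\leq K_0\delta\|a\|$ for
all $a\in A$. This functional is bounded, so it extends to a normal functional
on $A^{**}$. By \eqref{E.net},
\begin{equation}\label{E.ell}
|\omega(\tilde F(x))-\ell_\omega(x)|\leq K_0\delta\|x\|
\qquad\text{for all }x\in A^{**}.
\end{equation}
Since every $\ell_\omega$ is linear, $\tilde F$ is $2K_0\delta$-quasilinear.
Since every $\ell_\omega$ is normal, \eqref{E.ell} also implies the following.
\begin{enumerate}
\item[(*)] If $x_i\to x$ in $(A^{**})_{\leq1}$, $m_i\to m$ in $M$, and
$\|\tilde F(x_i)-m_i\|\leq\eta$ for all $i$, then
$\|\tilde F(x)-m\|\leq\eta+2K_0\delta$.
\end{enumerate}

Fix $x$ and $y$ in $(A^{**})_{\leq1}$, with nets $(a_i)$ and $(b_j)$ as in
\eqref{E.net}. Applying (*) to $a_i^*\to x^*$ and $F(a_i)^*\to\tilde F(x)^*$
gives $\tilde F(x^*)\approx\tilde F(x)^*$. For a fixed $i$, apply (*) to
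$a_ib_j\to a_iy$ and $F(a_i)F(b_j)\to F(a_i)\tilde F(y)$. This gives
\[
\|\tilde F(a_iy)-F(a_i)\tilde F(y)\|\leq(1+2K_0)\delta.
\]
Finally, apply (*) to $a_iy\to xy$ and
$F(a_i)\tilde F(y)\to\tilde F(x)\tilde F(y)$. We obtain
$\|\tilde F(xy)-\tilde F(x)\tilde F(y)\|\leq(1+4K_0)\delta$.
\end{proof}

\section{Nuclear domains}

\begin{prop}\label{P.linear}
Assume $A$ is nuclear, $M$ is a von Neumann algebra and $\delta$ is small. Every
$\delta$-morphism $F\colon A\to M$ is within $O(\delta)$ of a linear map
$L\colon A\to M$.
\end{prop}

\begin{proof}
Let $\tilde F$ be as in Proposition~\ref{P.bidual}, and let $D_i$, $\psi_i$ and
$\varphi_i$ be as in Theorem~\ref{T.HKW}. Fix $i$ and write
$\varphi_i(x)=\sum_k\lambda_kh_k\rho_k(x)$, where $\lambda_k\geq0$ and
$\sum_k\lambda_k=1$. Each $\tilde F\circ\rho_k$ is an $O(\delta)$-morphism on
$D_i$. By Proposition~\ref{P.fd} it is within $O(\delta)$ of a *-homomorphism
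$\theta_k\colon D_i\to M$. Define a linear map $L_i\colon A\to M$, of norm at
most $2$, by
\[
L_i(a)=\sum_k\lambda_kF(h_k)\,\theta_k(\psi_i(a)).
\]
For $a\in A_{\leq1}$ and $x=\psi_i(a)$ we have
\[
F(\varphi_i(x))\approx\sum_k\lambda_kF(h_k\rho_k(x))
\approx\sum_k\lambda_kF(h_k)\tilde F(\rho_k(x))\approx L_i(a).
\]
The first step is Theorem~\ref{T.2}(a), and its error is at most $K_0\delta$
regardless of the number of terms. In the other two steps we take convex
combinations of errors of size $O(\delta)$. By Lemma~\ref{L.basic}(3),
\[
\|L_i(a)-F(a)\|\leq O(\delta)+2\|\varphi_i\psi_i(a)-a\|.
\]
Any point-weak* cluster point $L$ of the net $(L_i)$ is as required.
\end{proof}

The next proposition is Johnson's (\cite{Jo:AMNM}). We give the proof to make it
clear that the constants are universal.

\begin{prop}\label{P.Johnson}
Assume $A$ is unital and nuclear, $M$ is a von Neumann algebra and $\delta$ is
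small. Every linear $\delta$-morphism $L\colon A\to M$ is within $O(\delta)$ of
a *-homomorphism.
\end{prop}

\begin{proof}
By Lemma~\ref{L.basic}(4) we may assume $L(1)=1$. Fix a net as in
Theorem~\ref{T.Haagerup}, and write $\lim$ for the weak* limit along a fixed
ultrafilter refining it.

Let $T\colon A\to M$ be any unital linear map with $\|T\|\leq2$. Let
$T^\vee(x,y)=T(xy)-T(x)T(y)$, let $\eta$ be the norm of this bilinear map, and
define
\[
R(x)=\lim\sum_kT(a_k)T^\vee(b_k,x).
\]
Then $R$ is linear, $R(1)=0$ and $\|R\|\leq2\eta$. Expanding both sides shows
that
\[
T^\vee(b,xy)-T^\vee(b,x)T(y)=T^\vee(bx,y)-T(b)T^\vee(x,y).
\]
Using this identity and the approximate diagonal property, we get
\begin{multline*}
R(xy)-R(x)T(y)\\
=\lim\sum_kT(xa_k)T^\vee(b_k,y)
-\Bigl(\lim\sum_kT(a_k)T(b_k)\Bigr)T^\vee(x,y).
\end{multline*}
Let $x$ and $y$ be contractions. The first limit is within $\eta^2$ of
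$T(x)R(y)$, and the second is within $\eta$ of $1$. Hence
\[
(T+R)^\vee(x,y)=T^\vee(x,y)+R(xy)-R(x)T(y)-T(x)R(y)-R(x)R(y)
\]
has norm at most $6\eta^2$. Start with $T=L$ and iterate the passage from $T$ to
$T+R$. Since $\delta$ is small, $\eta$ is at least halved at each step and the
norms stay below $2$. The limit is a unital algebra homomorphism
$S\colon A\to M$ with $\|S-L\|=O(\delta)$.

The homomorphism $S^\dagger(x)=S(x^*)^*$ satisfies $\|S^\dagger-S\|=O(\delta)$.
Therefore $t=\lim\sum_kS^\dagger(a_k)S(b_k)$ satisfies $t\approx1$, and
$S^\dagger(x)t=tS(x)$ for all $x$. Taking adjoints shows that $t^*$ satisfies the
same identity. So does $r=(t+t^*)/2$, which is positive, invertible and within
$O(\delta)$ of $1$. Then $\Theta(x)=r^{1/2}S(x)r^{-1/2}$ defines a
*-homomorphism within $O(\delta)$ of $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.1}]
If $\e$ is not small, then $\Theta=0$ works for a large enough $K$. Assume $\e$
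is small. By Lemma~\ref{L.basic}(2), $\Lambda$ is within $\e$ of an
$O(\e)$-morphism. By Proposition~\ref{P.bidual} this map extends to an
$O(\e)$-morphism $F$ on the unital nuclear algebra $A+\bbC1\subseteq A^{**}$. By
Proposition~\ref{P.linear}, $F$ is within $O(\e)$ of a linear map, which is an
$O(\e)$-morphism by Lemma~\ref{L.basic}(1). By Proposition~\ref{P.Johnson} the
latter is within $O(\e)$ of a *-homomorphism. Its restriction to $A$ is as
required.
\end{proof}

\section{Approximate isomorphisms and reduced products}

\begin{proof}[Proof of Theorem~\ref{T.3}]
With $\gamma$ as in Theorem~\ref{T.KK}, choose $\e_0$ such that
$(K+1)\e_0<\min(1,\gamma)$. Represent $B$ faithfully on a Hilbert space $H$, and
let $\Lambda$ be the given map. By Theorem~\ref{T.1} there is a *-homomorphism
$\Theta\colon A\to\cB(H)$ within $K\e_0$ of $\Lambda$. If $\|a\|=1$, then
$\|\Theta(a)\|\geq1-(K+1)\e_0>0$, so $\Theta$ is injective. Every $\Lambda(a)$ is
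within $\e_0$ of $B_{\leq1}$, and every element of $B_{\leq1}$ is within $\e_0$
of some $\Lambda(a)$. Hence the Hausdorff distance between the unit balls of
$\Theta[A]$ and $B$ is at most $(K+1)\e_0$. By Theorem~\ref{T.KK},
$A\cong\Theta[A]\cong B$.
\end{proof}

The set-theoretic half of Farah's method has already been carried out for
reduced products. The following is a special case of the results of McKenney
and Vignati (\cite{MV:Forcing}; see also \cite{Vi}).

\begin{thm}\label{T.MV}
Assume TA and MA. Let $A_n$ and $B_n$ be as in Theorem~\ref{T.4}, and let $\Phi$
be an isomorphism between their reduced products. There are a bijection $g$
between cofinite subsets of $\bbN$ and maps $\Lambda_n\colon A_n\to B_{g(n)}$
such that, for every $a=(a_n)\in\prod_nA_n$, the sequence whose $g(n)$-th entry
is $\Lambda_n(a_n)$ represents the image under $\Phi$ of the class of $a$. \qed
\end{thm}

\begin{proof}[Proof of Theorem~\ref{T.4}]
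A bijection $g$ as in the statement clearly induces an isomorphism. For the
converse, fix $\Phi$, $g$ and $\Lambda_n$ as in Theorem~\ref{T.MV}. By
Theorem~\ref{T.3}, it suffices to show that the restriction of $\Lambda_n$ to
the unit ball is an $\e_0$-approximate *-isomorphism for all but finitely many
$n$. We can then shrink the domain of $g$.

Assume otherwise. Then one of the defining conditions fails for all $n$ in an
infinite set $X$. Choose witnesses for $n\in X$, and extend them by zero to
bounded sequences. Note that $\|\Lambda_n(0)\|\to0$. If the failing condition
concerns sums, products, adjoints or norms, these sequences contradict the fact
that $\Phi$ is an isometric *-homomorphism. If it concerns scalars $z_n$, shrink
$X$ so that $z_n$ converges to some $z$. Then $(z_na_n)$ and $(za_n)$ have the
same class, and we contradict the linearity of $\Phi$.

In the remaining case there are contractions $b_n\in B_{g(n)}$, for $n\in X$, at
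distance at least $\e_0$ from $\Lambda_n[(A_n)_{\leq1}]$. The preimage under
$\Phi$ of their class is represented by a sequence of contractions $(a_n)$. Then
$\|\Lambda_n(a_n)-b_n\|\to0$ along $X$, a contradiction.
\end{proof}

\section{Concluding remarks}

The target in Theorem~\ref{T.1} cannot be an arbitrary C*-algebra. Johnson
constructed arbitrarily close copies of $C[0,1]\otimes\cK(H)$ such that no
isomorphism between them is uniformly close to the inclusion
(\cite{Jo:Counter}). Separability cannot be dropped from Theorem~\ref{T.3},
since Choi and Christensen found arbitrarily close nonseparable nuclear
C*-algebras that are not isomorphic (\cite{ChCh}). In both cases, choosing for
each contraction in one algebra a nearby contraction in the other gives an
approximate *-isomorphism.

Our arguments leave the following question open.

\begin{problem}
Is there a universal constant $K$ such that every $\e$-approximate
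*-homomorphism from an arbitrary C*-algebra into $\cB(H)$ is within $K\e$ of a
*-homomorphism?
\end{problem}

By Proposition~\ref{P.bidual}, it suffices to answer it for domains that are von
Neumann algebras.

The proof of Theorem~\ref{T.2} uses the C*-algebra structure only through
Lemma~\ref{L.Poincare}. It therefore shows that a Banach space is a $K$-space
whenever its dual satisfies the inequality of that lemma, for all functions with
mean zero and with a constant independent of $m$.

\end{document}
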